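\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{nonumbertheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\HP}{\mathbb{H}\mathrm{P}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Ext}{Ext}

\title[Positive curvature and torus symmetry of logarithmic rank]{Positive curvature and torus symmetry\\ of logarithmic rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Euler characteristic and signature of closed, simply connected, even-dimensional manifolds with positive sectional curvature and $T^4$ symmetry in all dimensions up to $22$. They agree with those of a rank one symmetric space, and this fails in dimension $24$. The same conclusion holds for $T^d$ symmetry with $d\geq5$ in dimensions up to $3\cdot2^{d-1}-4$. Nothing is assumed about the Betti numbers. For rationally elliptic manifolds, we obtain a rational homotopy classification in the same range.
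\end{abstract}

\maketitle

\section*{Introduction}

The Grove symmetry program asks how much of the topology of a positively curved manifold is determined by a large isometry group. Here we consider closed, simply connected manifolds of even dimension $n$ with $T^d$ symmetry, meaning that a $d$--dimensional torus acts effectively by isometries.

The classifications of Grove--Searle \cite{GS}, Fang--Rong \cite{FR}, and Wilking \cite{Wil} require $d$ to grow linearly with $n$. Wilking's homotopy classification, for example, assumes $n\geq10$ and $d\geq\frac n4+1$. Below this threshold, Dessai \cite{De} computed the Euler characteristic $\chi$ and the signature $\sigma$ in dimension $8$, and Amann and Kennard \cite{AK} treated dimensions $10$ through $16$. Krishnan and Wiemeler \cite{KW} later upgraded the result in dimension $10$ to a homotopy classification. For $T^4$ symmetry, Theorems 7.1 and 8.1 of \cite{AK} contain the following.

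\begin{nonumbertheorem}[Amann--Kennard]
A closed, simply connected, positively curved manifold of dimension $14$ or $16$ with $T^4$ symmetry has the Euler characteristic and, up to sign, the signature of a compact rank one symmetric space of the same dimension.
\end{nonumbertheorem}

Our main result extends this to the largest possible initial range of dimensions, and to tori of every higher rank.

\begin{nonumbertheorem}[Theorem \ref{thm:main}]
Let $M^n$ be a closed, simply connected, even-dimensional Riemannian manifold with positive sectional curvature and $T^d$ symmetry. Assume that
\[d=4\text{ and }n\leq22,\qquad\text{or}\qquad d\geq5\text{ and }n\leq3\cdot2^{d-1}-4.\]
Then one of the following occurs:
\begin{itemize}
\item $\chi(M)=2$.
\item $\chi(M)=\frac n2+1$.
\item $n\equiv0\bmod4$ and $\chi(M)=\frac n4+1$.
\item $n=16$ and $\chi(M)=3$.
\end{itemize}
In each case, $|\sigma(M)|$ is $0$ if $\chi(M)$ is even and $1$ if $\chi(M)$ is odd.
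\end{nonumbertheorem}

These values are realized by $\s^n$, $\CP^{n/2}$, $\HP^{n/4}$, and the Cayley plane. The bound $n\leq22$ is optimal. The Wallach manifold $W^{24}=\mathrm F_4/\mathrm{Spin}(8)$ has positive curvature \cite{Wa}, $T^4$ symmetry, and Euler characteristic $6$, whereas the list above gives $2$, $13$, and $7$.

For $d=4,5,6,7$, the theorem reaches dimensions $22$, $44$, $92$, $188$, while Wilking's reaches $12$, $16$, $20$, $24$. It applies whenever $d\geq\max\{4,\log_2n\}$. To our knowledge, the best previous upper bound under a logarithmic assumption is $\chi(M)<2^{3(\log_2n)^2}$ for $d\geq\log_{4/3}n$, from \cite{AK14}. Positivity of $\chi(M)$ is known under much weaker hypotheses. After work of Kennard \cite{Ke}, Kennard--Wiemeler--Wilking \cite{KWW}, and Nienhaus \cite{Ni}, it was proved for $T^3$ symmetry by Nienhaus and Wulle \cite{NW}.

If the odd Betti numbers are assumed to vanish, then the rational cohomology of $M$ is known in all even dimensions for $T^7$ symmetry \cite{KWW} and for $T^6$ symmetry \cite{Ni}. Our second result covers $T^4$ and $T^5$ in the range above. For $T^4$ it is again sharp, because of $W^{24}$.

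\begin{nonumbertheorem}[Theorem \ref{thm:elliptic}]
Let $M$ be as in the previous theorem. If its odd Betti numbers vanish, in particular if it is rationally elliptic, then $M$ is rationally homotopy equivalent to a compact rank one symmetric space.
\end{nonumbertheorem}

We do not know whether a dimension bound is needed for $d\geq5$. We also do not extend the statements in \cite{AK} about integral homology and the elliptic genus, or the theorem there on $T^3$ symmetry in dimension $12$.

The proof has three parts, and each draws on earlier work. First, we compute the cohomology of the fixed-point components of subgroups of codimension two (Sections \ref{sec:product} and \ref{sec:ranktwo}). The main input is a theorem from the recent preprint \cite{NW}. That theorem leaves open the ring of $\s^2\times\HP^k$, which we exclude in our setting, using in one step the Pontryagin class argument of \cite{NW}.

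Second, we compute $\chi$ and $\sigma$ when the one-skeleton of the action is connected (Sections \ref{sec:counting} and \ref{sec:recognition}). The analysis of the one-skeleton follows ideas of Goertsches--Wiemeler \cite{GW} and of \cite{KWW}, and real projective geometry was brought into it in \cite{Ni}. Those papers assume equivariant formality. We replace it by a splitting argument for the reflexive hull of equivariant cohomology (cf.\ \cite{AFP}).

Third, we prove that the one-skeleton is connected (Section \ref{sec:connected}). This would be automatic if the odd Betti numbers vanished, and it is the only part that needs a dimension bound when $d\geq6$. We average over involutions at two fixed points, an idea from \cite{AK14,AK}. The new feature is that we use different involutions at the two points.

\tableofcontents

\section{Preliminaries}\label{sec:prelim}

Cohomology has rational coefficients. Throughout, $M$ is closed, simply connected, and positively curved of dimension $n=2m$, and $T=T^d$ acts effectively by isometries, with $d\geq4$. We put $V=H^2(BT)$ and $\Lambda=H^*(BT)=\Sym V$. The hypothesis of the main theorem reads
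\begin{equation}\label{range}
d=4\text{ and }m\leq11,\qquad\text{or}\qquad d\geq5\text{ and }m\leq3\cdot2^{d-2}-2.
\end{equation}

A \emph{face} is a component $P$ of the fixed-point set of a closed subgroup of $T$. Faces are totally geodesic, orientable, and even-dimensional (see \cite[Section 1]{KWW}). Hence they are simply connected by Synge's theorem, and they contain fixed points of $T$ by Berger's theorem. We write $m(P)=\frac12\dim P$. Let $T_P$ be the quotient of $T$ that acts effectively on $P$. Its dimension is the \emph{rank} $r(P)$, and $d-r(P)$ is the \emph{corank}. Its character lattice $L_P$ is generated by the weights of $P$ at any fixed point, and $V_P\subseteq V$ denotes the span of $L_P$. Condition \eqref{range} passes to faces of corank zero.

A face is \emph{toral} in a face $Y$ if it is a component of the fixed-point set of a subtorus acting on $Y$. When $Y$ is not named, it is $M$. The \emph{vertices} are the components of $M^T$, and $\chi(P)$ is the sum of $\chi(F)$ over the vertices $F\subseteq P$. For such a vertex and a subspace $U\subseteq V$, let $P_F(U)$ be the component through $F$ of the fixed-point set in $P$ of the subtorus annihilated by $U$. A \emph{direction} is a one-dimensional subspace.

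The \emph{one-skeleton} of $P$ is the union of its toral faces of rank at most one. If $P$ has no odd cohomology, then its one-skeleton is connected by the Chang--Skjelbred lemma \cite{CS}. In this case, the localization theorem also gives
\begin{equation}\label{eval}
H_T^*(P)\otimes_\Lambda\C_\xi\cong H^*(P^\xi;\C)
\end{equation}
for $\xi$ in the complexified Lie algebra of $T$ (see \cite{AP}). Here $\C_\xi$ denotes evaluation at $\xi$, and $P^\xi$ is the fixed-point set of the smallest subtorus whose complexified Lie algebra contains $\xi$.

We use the following results without further reference.

\begin{theorem}[Frankel \cite{Fr}, Wilking \cite{Wil}]
Let $P,P'$ be faces contained in a face $Y$, with $m(P)\leq m(P')$.
\begin{enumerate}
\item (Frankel's theorem) If $m(P)+m(P')\geq m(Y)$, then $P$ and $P'$ intersect.
\item (Connectedness lemma) In that case, $P\cap P'\to P$ is $(\dim P+\dim P'-\dim Y)$--connected. If $P$ has codimension $k$ and is fixed by a circle acting non-trivially on $Y$, then $P\to Y$ is $(\dim Y-2k+2)$--connected.
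\item (Periodicity) If $P$ has codimension $k$ and $P\to Y$ is $(\dim P-l)$--connected with $2l<\dim P$, then multiplication by some $\theta\in H^k(Y)$ maps $H^i(Y)$ onto $H^{i+k}(Y)$ for $l\leq i<\dim P-l$, and it is injective for $l<i\leq\dim P-l$.
\end{enumerate}
\end{theorem}

Call a face \emph{standard} if it is a point or has the cohomology ring of a sphere or of a complex or quaternionic projective space. Toral faces of a standard face are standard (see \cite[Chapter VII]{Br}). A face has \emph{product type} if it has the cohomology ring of $\s^2\times\HP^k$ with $k\geq1$. By Poincar\'e duality, this holds whenever the cohomology is generated by nonzero classes $x\in H^2$ and $u\in H^4$ with $x^2=0$.

\begin{theorem}\label{thm:known}
A face $Y$ is standard in each of the following cases.
\begin{enumerate}
\item $r(Y)=m(Y)$, or $Y$ has a toral face of codimension two \cite{GS}.
\item $\dim Y=10$ and $r(Y)\geq3$ \cite{KW}.
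\item $\dim Y=12$, $r(Y)\geq3$, and $Y$ has a toral face of codimension four \cite[Lemmas 6.3 and 6.4]{AK}.
\end{enumerate}
\end{theorem}

If $Q$ is toral in $Y$, then the weights of its normal bundle are nonzero modulo $V_Q$. We call the directions that they span in $V/V_Q$ the \emph{normal directions}. Each determines a toral face of $Y$ of rank $r(Q)+1$ containing $Q$. Half of the codimension of $Q$ in this face is the \emph{multiplicity} of the direction. The next reduction is from \cite[Section 1]{KWW}.

\begin{lemma}[Thinning lemma]
Every face $Q$ of corank $c$ is toral in a face $M'$ of corank zero with the following property: any $c$ normal weights of $Q$ in $M'$ that are independent modulo $V_Q$ generate $L_{M'}/L_Q$. If $c=2$, these weights are congruent modulo $L_Q$ to $\pm\alpha$, $\pm\beta$, or $\pm(\alpha+\beta)$ for some basis $\alpha,\beta$.
\end{lemma}

\begin{proof}
Fix a vertex of $Q$. Among the lattices generated by $L_Q$ and $c$ weights at this vertex that are independent modulo $V_Q$, choose a minimal one, $L$. Let $M'$ be the component containing $Q$ of the fixed-point set of the common kernel of $L$. Then $Q$ is toral in $M'$ because $L\cap V_Q=L_Q$, and minimality gives the stated property. The last claim follows because any two independent weights have determinant $\pm1$.
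\end{proof}

Call $Q$ \emph{transverse} if it is toral in a face of rank $r(Q)+2$ in which it has exactly two normal directions. The Sylvester--Gallai theorem says that a finite, non-collinear subset of a real projective space has exactly two points on some line. As observed in \cite{NW}, it implies that every face of corank at least three is transverse.

\begin{theorem}[Nienhaus--Wulle, Nienhaus]\label{thm:NW}
A transverse face is standard or of product type \cite[Theorem E]{NW}. A face of corank at least four is standard \cite[Theorem A]{Ni}.
\end{theorem}

In particular, every vertex has positive Euler characteristic.

For a standard face $P$ of positive dimension, let $2e(P)$ be the degree of the generator of its cohomology, so that
\[m(P)=e(P)(\chi(P)-1),\qquad\text{and}\qquad e(P)\leq2\ \text{ if }\chi(P)\geq3.\]
Lift the generator to $x\in H_T^*(P)$. If $F_i\subseteq P$ is a vertex and $y_i$ generates its cohomology, write $x|_{F_i}=q_i+\ell_iy_i+\cdots$ with coefficients in $\Lambda$. We write $\doteq$ for equality up to a nonzero rational factor, and we identify a direction with a linear form spanning it.

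\begin{lemma}\label{lem:standard}
Put $R_\lambda=P_{F_i}(\lambda)$ for each direction $\lambda$. For $j\neq i$,
\[q_i-q_j\doteq\prod_{\lambda:\,F_j\subseteq R_\lambda}\lambda^{e(R_\lambda)}.\]
If $\dim F_i>0$, then $e(R_\lambda)\geq e(F_i)$ and $\ell_i\doteq\prod_\lambda\lambda^{e(R_\lambda)-e(F_i)}$.
\end{lemma}

\begin{proof}
By \eqref{eval}, $x$ generates $H^*(P^\xi;\C)$ for every $\xi$. Hence $q_i(\xi)=q_j(\xi)$ exactly when $F_i$ and $F_j$ lie in the same component of $P^\xi$. Similarly, $\ell_i(\xi)\neq0$ if $F_i$ is a component of $P^\xi$. So $q_i-q_j$ and $\ell_i$ are products of weights at $F_i$, and $\lambda$ divides $q_i-q_j$ exactly when $F_j\subseteq R_\lambda$.

It remains to find the exponents. Let $z$ be an equivariant generator for $R_\lambda$ that is pulled back from the circle acting on $R_\lambda$ and vanishes at the points of $F_i$. By homogeneity and the previous paragraph, its value at $F_j$ is $\doteq\lambda^{e(R_\lambda)}$, and the coefficient of $y_i$ in $z|_{F_i}$ is $\doteq\lambda^{e(R_\lambda)-e(F_i)}$. Now $x|_{R_\lambda}=q_i+a_1z+a_2z^2+\cdots$, and $\lambda$ does not divide $a_1$, by \eqref{eval} at a generic zero of $\lambda$. The formulas follow.
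\end{proof}

\section{Product lemmas}\label{sec:product}

This section provides the tools for excluding faces of product type. The first is in the spirit of the $b_3$ lemma of \cite{KWW}.

\begin{lemma}\label{lem:odd}
Let a circle $S\subseteq T$ act on a face $Y$, let $Q$ be a component of $Y^S$ of codimension $k$, and let $j\leq k+1$ be odd. Assume that $Q\to Y$ is $(\dim Y-j-1)$--connected, and that the other components of $Y^S$ have dimension less than $j$ and no odd cohomology. Then $H_S^j(Y)=0$.
\end{lemma}

\begin{proof}
Put $X=Y\setminus Q$. By duality, $H^i(X)=0$ for $i>j$, and hence $H^i(X,X^S)=0$ for $i>j$. By the Gysin sequence, multiplication by the generator of $H^*(BS)$ is injective on $H_S^i(X,X^S)$ for $i\geq j$. This module is torsion by the localization theorem, so $H_S^j(X,X^S)=0$. As $H_S^j(X^S)=0$, we get $H_S^j(X)=0$. Finally, $H_S^{j-k}(Q)\to H_S^j(Y)\to H_S^j(X)$ is exact, and its first term vanishes because $j-k$ is odd and at most one.
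\end{proof}

\begin{lemma}[Extension lemma]
Assume that no face of rank at most two has odd cohomology. Let $Q$ be a transverse face of product type and rank at most two, and suppose that the smaller of its two multiplicities satisfies $\mu\leq m(Q)+1$. Then some face of rank $r(Q)+1$ has product type.
\end{lemma}

\begin{proof}
Let $W$ be the face in which $Q$ is transverse. Let $Y$ and $Y'$ be the faces determined by the two normal directions, with multiplicities $\mu\leq\mu'$. Put $f=\dim Q=4k+2$. Then $Q=Y\cap Y'$, and $Q\to Y$ is $f$--connected. The generators of $H^*(Q)$ therefore extend to $x\in H^2(Y)$ and $u\in H^4(Y)$ with $x^2=0$, and $H^i(Y)\cong H^i(Q)$ for $i\leq f$.

Let $\theta\in H^{2\mu}(Y)$ be the periodicity element. If $\mu\leq m(Q)$, then $\theta$ is a polynomial in $x$ and $u$. These classes then generate $H^*(Y)$, so $Y$ has product type.

Suppose that $\mu=m(Q)+1$, so $\dim Y=2f+2$. Let $S$ be a circle with $Q$ as a component of $Y^S$. The other components have dimension at most $f$ by Frankel's theorem, so $H_S^{f+1}(Y)=0$ by Lemma \ref{lem:odd}. Since $H_S^f(Y)$ injects into the free $H^*(BS)$--module $H_S^*(Q)$, the Gysin sequence gives $H^{f+1}(Y)=0$. Thus $Y$ has no odd cohomology, $\chi(Y)=2\chi(Q)$, and $\theta$ spans $H^{f+2}(Y)$. It now suffices to show that $u^{k+1}\neq0$.

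For this we follow the argument of \cite{NW}. Let $K\subseteq T_W$ be the two-torus fixing $Q$. Lift $x$ and $u$ to the classes in $H_K^*(Y)$ that restrict to $x\otimes1$ and $u\otimes1$ on $Q$. Then $x^2=0$ equivariantly. Suppose that $u^{k+1}=0$ in $H^*(Y)$. Equivariantly, $u^{k+1}$ is then an $H^*(BK)$--linear combination of the classes $u^i$ and $xu^i$ with $i\leq k$, and restricting to $Q$ shows that this combination is trivial. So $x$ and $u$ vanish at every point of $Y^K$. Hence every class in $H_K^4(Y)$ takes the same value at all of these points.

Apply this to the first Pontryagin class of the normal bundle of $Y$ in $W$, whose value at a fixed point is the sum of the squares of the weights. At $Q$, these weights are multiples of a single weight $\beta$. The same therefore holds at any other component $C$ of $Y^K$, and such a component exists because $\chi(Y)>\chi(Q)$. The circle annihilated by $\beta$ then has a fixed-point component through $C$ of dimension at least $2\mu'$. This component meets $Y'$ by Frankel's theorem, so it equals $Y'$. Thus $C\subseteq Y\cap Y'=Q$, a contradiction.
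\end{proof}

\begin{lemma}[Three squares lemma]
Let $Y$ be a face of rank three whose toral faces of rank at most two are standard or of product type. Then $Y$ does not have product type.
\end{lemma}

\begin{proof}
Suppose that it does, and lift the generators $x$ and $u$ to $T_Y$--equivariant cohomology. By completing the square, we may assume that $x^2\in\Sym^2V_Y$. Then $x^2=\gamma^2$, where $\gamma$ is the value of $x$ at some fixed point. Choose a two-torus $K\subseteq T_Y$ on which $\gamma$ vanishes. Now $H_K^*(Y)$ is free over $H^*(BK)[x]/(x^2)$. By \eqref{eval}, $x$ restricts to a nonzero class of square zero on each component $P$ of the fixed-point set of each non-trivial subtorus of $K$. Each such $P$ is therefore $\s^2$ or of product type. In particular, $b_2(P)=1$ and $\chi(P)=m(P)+1$.

Let $C_0,C_1,\ldots$ be the components of $Y^K$, and let $q_i\in H^4(BK)$ be the value of $u$ at $C_i$. By \eqref{eval}, $C_i$ and $C_j$ lie in the same component of $Y^\xi$ exactly when $q_i(\xi)=q_j(\xi)$. So for $i\neq j$, the binary quadratic form $q_i-q_j$ is nonzero. It has a non-trivial complex zero, so $C_i$ and $C_j$ lie in a common fixed-point component $P$ of a circle $K'\subseteq K$, annihilated by some $\lambda$. We have $H_K^*(P)=H_{K/K'}^*(P)\otimes H^*(BK')$, and each class of degree two takes the same value at $C_i$ and $C_j$, because $x$ spans $H^2(P)$. Hence $q_i-q_j\doteq\lambda^2$.

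Choose independent weights $\lambda_1,\lambda_2$ of $K$ at $C_0$. The corresponding components $P$ have larger dimension than $C_0$, and so larger Euler characteristic. They therefore contain further components $C_1$ and $C_2$, with $q_1-q_0\doteq\lambda_1^2$ and $q_2-q_0\doteq\lambda_2^2$. But then $q_1-q_2$ is not a multiple of a square.
\end{proof}

\section{Faces of rank two}\label{sec:ranktwo}

\begin{theorem}\label{thm:ranktwo}
If \eqref{range} holds, then every face of rank at most two is standard.
\end{theorem}

For $d\geq6$, this is part of Theorem \ref{thm:NW}. A face of rank at most one is toral in a face of rank two, so it suffices to consider rank two.

\begin{proof}[Proof for $d=5$]
Here $m\leq22$, and all faces of rank at most two are standard or of product type. By the three squares lemma, no face of rank three has product type.

Suppose that $Q$ has rank two and product type, and let $M'$ be as in the thinning lemma. Reduction modulo two identifies the normal directions of $Q$ in $M'$ with a spanning subset of the Fano plane, and it preserves collinearity and non-collinearity. By the Sylvester--Gallai theorem, the subset is proper. By inspection, either it has three points, or at least four of its points lie on lines containing exactly two.

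In the first case, the face determined by any normal direction is transverse. It contains $Q$ as a toral face, so it is not standard, and hence it has product type. In the second case, the four multiplicities sum to at most $22-3$. So $Q$ is transverse with smaller multiplicity at most $4\leq m(Q)+1$, and the extension lemma applies. Both cases produce a face of rank three and product type, a contradiction.
\end{proof}

For the rest of the section, $d=4$ and $m\leq11$. Call a face $Q$ of rank two \emph{exceptional} if $m=11$, $m(Q)=5$, we have $M'=M$ in the thinning lemma, and there are three normal directions, each of multiplicity two.

\begin{lemma}\label{lem:trichotomy}
Every face $Q$ of rank two is standard, transverse, or exceptional.
\end{lemma}

\begin{proof}
We may assume that $m(Q)\geq3$, by Theorem \ref{thm:known}, and that $Q$ has three normal directions in $M'$. Let $\mu$ be the smallest multiplicity, and let $Y$ be the corresponding face. Then $m(Q)+3\mu\leq11$, so $\mu\leq2$. If $\mu=1$, or if $\mu=2$ and $m(Q)\leq4$, then $Y$ is standard by Theorem \ref{thm:known}, and so is $Q$. The remaining case is the exceptional one.
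\end{proof}

\begin{lemma}\label{lem:exceptional}
Let $Q$ be exceptional, and let $Y\supseteq Q$ be a face of rank three. Then $Q\to Y$ is $8$--connected, and the following hold.
\begin{enumerate}
\item $Q$ and $Y$ have no odd cohomology.
\item $Q$ has product type if and only if $Y$ does.
\item $Q$ is standard if $b_2(Q)=0$, or if $H^2(Q)$ is spanned by a class of nonzero square.
\end{enumerate}
\end{lemma}

\begin{proof}
The face $Y$ is determined by one of the three normal directions. So $\dim Y=14$, and $Q$ is a component of $Y^S$ of codimension four for some circle $S$. This gives the connectivity. The other components of $Y^S$ are points and $2$--spheres. By Lemma \ref{lem:odd}, $H_S^5(Q)\cong H_S^5(Y)=0$, so $b_3$ and $b_5$ vanish for both $Q$ and $Y$.

The periodicity element $\theta\in H^4(Y)$ gives surjections from degrees $2\leq i<8$ and injections from degrees $2<i\leq8$. With Poincar\'e duality, it follows that $b_7(Y)=0$ and $b_2(Y)\geq b_6(Y)=b_4(Y)$. This proves (1), and it shows that $Y$ is a rational sphere if $b_2=0$. If $b_2=b_4=1$, then $\theta\neq0$, and $H^*(Y)$ is generated by $\theta$ and $H^2(Y)$. Statements (2) and (3) follow.
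\end{proof}

\begin{lemma}\label{lem:noproduct}
No face of rank at most three has product type.
\end{lemma}

\begin{proof}
Suppose that $Y$ has rank three and product type. Any exceptional face in $Y$ has product type by Lemma \ref{lem:exceptional}. So the three squares lemma applies and gives a contradiction.

Now let $Q$ have product type and rank at most two. It is transverse or exceptional. If it is transverse, then its smaller multiplicity is at most $(11-3)/2=4\leq m(Q)+1$. The extension lemma or Lemma \ref{lem:exceptional} therefore yields a face of product type and rank $r(Q)+1$. Repeating this step, we reach rank three.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ranktwo} for $d=4$]
By Lemmas \ref{lem:trichotomy} and \ref{lem:noproduct}, a face of rank at most two is standard unless it is exceptional. Let $Q$ be exceptional with $b_2(Q)>0$, and let $Y$ be as in Lemma \ref{lem:exceptional}.

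Let $F\subseteq Q$ be a vertex, let $\alpha$ be a weight of $Q$ at $F$, and let $\delta$ be a weight at $F$ of the normal bundle of $Q$ in $Y$. We claim that $P=Y_F(\spn(\alpha,\delta))$ is standard. It contains the standard face $R=Y_F(\alpha)$ with codimension two or four. If $P$ is exceptional, then $\dim R\geq6$ and $R\to P$ is $4$--connected. So $H^2(P)$ is zero or spanned by a class of nonzero square, and the claim follows from Lemma \ref{lem:exceptional}.

Let $x\in H^2(Y)\cong H^2(Q)$ be nonzero. Then $x$ is nonzero on some face $Y_F(\alpha)\subseteq Q$. Otherwise an equivariant lift would be constant on the connected one-skeleton of $Q$, and hence on $Q$. So $x$ generates the cohomology of the standard face $P$. Thus $x^2\neq0$, and $x$ is nonzero on $Y_F(\delta)$. Applying the claim to $\delta$ and the other weights of $Q$ at $F$, we see that $x$ is nonzero on every toral face of $Q$ of rank one through $F$.

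Since the one-skeleton is connected, every nonzero $x$ is nonzero on every toral face of $Q$ of rank one. Hence $b_2(Q)=1$, and $Q$ is standard by Lemma \ref{lem:exceptional}.
\end{proof}

\section{Counting lemma}\label{sec:counting}

From now on we assume \eqref{range}. Let $Y$ be a face of positive dimension, with vertices $F_i$. For $i\neq j$, let $A_{ij}$ be the multiset of directions $\lambda$ with $F_j\subseteq Y_{F_i}(\lambda)$, where $\lambda$ has multiplicity $e(Y_{F_i}(\lambda))$. If $\dim F_i>0$, let $Z_i$ be the multiset in which $\lambda$ has multiplicity $e(Y_{F_i}(\lambda))-e(F_i)$. The direction of each nonzero weight at $F_i$ belongs to some $A_{ij}$ or to $Z_i$.

We write $|A\cap U|$ for the number of elements of $A$, with multiplicity, that lie in a subspace $U$. If $\dim U\leq2$ and $P=Y_{F_i}(U)$, then Theorem \ref{thm:ranktwo} and Lemma \ref{lem:standard} give
\begin{equation}\label{local}
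|A_{ij}\cap U|=\begin{cases}e(P)&\text{if }F_j\subseteq P,\\0&\text{otherwise,}\end{cases}
\qquad\qquad e(F_i)+|Z_i\cap U|=e(P).
\end{equation}

For a component $\Gamma$ of a one-skeleton, let $\chi(\Gamma)$ be the sum of the Euler characteristics of its vertices.

\begin{lemma}[Counting lemma]
Let $\Gamma$ be a component of the one-skeleton of $Y$.
\begin{enumerate}
\item Let $F_i,F_j,F_l$ be distinct vertices, and let $U$ be a subspace that contains an element of $A_{il}$. Then $|A_{ij}\cap U|=|A_{jl}\cap U|$. If $\dim F_i>0$, then $e(F_i)+|Z_i\cap U|=|A_{il}\cap U|$, and this does not require a third vertex.
\item There is an integer $e>0$ such that $|A_{ij}|=e$ for all distinct vertices of $\Gamma$, and $e(F_i)+|Z_i|=e$ for all vertices of $\Gamma$ of positive dimension. Moreover,
\[m(Y)=e\,(\chi(\Gamma)-1).\]
\item Let $P_1,P_2$ be toral in $Y$ with $m(P_1)+m(P_2)\geq m(Y)$. If $\Gamma_k\subseteq\Gamma$ is a component of the one-skeleton of $P_k$ for $k=1,2$, then $\Gamma_1$ and $\Gamma_2$ share a vertex.
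\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta\in A_{il}$ lie in $U$. If $U=\beta$ or if $U$ is a plane containing $\beta$, then $Y_{F_i}(U)=Y_{F_l}(U)$, and (1) follows from \eqref{local}. In general, sum over the planes between $\beta$ and $U$.

Taking $U=V$ in (1) shows that $A_{ij}$ is non-empty for all distinct vertices of $\Gamma$, and that $e$ exists. Fix a vertex $F_0\subseteq\Gamma$ and put $R_\lambda=Y_{F_0}(\lambda)$. We have $m(Y)-m(F_0)=\sum_\lambda(m(R_\lambda)-m(F_0))$. Substituting $m(R_\lambda)=e(R_\lambda)(\chi(R_\lambda)-1)$ and expanding $\chi(R_\lambda)$ as a sum over vertices, we obtain
\[m(Y)=\sum_{j\neq0}\chi(F_j)\,|A_{0j}|+(\chi(F_0)-1)\bigl(e(F_0)+|Z_0|\bigr),\]
where the last term is absent if $F_0$ is a point. This proves (2).

The multisets for $P_k$ are contained in those for $Y$, so (2) gives $m(P_k)\leq e(\chi(\Gamma_k)-1)$. Hence $\chi(\Gamma_1)+\chi(\Gamma_2)>\chi(\Gamma)$, which proves (3).
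\end{proof}

\section{Recognition theorem}\label{sec:recognition}

\begin{theorem}\label{thm:recognition}
If \eqref{range} holds and the one-skeleton of $M$ is connected, then $\chi(M)$ and $|\sigma(M)|$ are as stated in the introduction.
\end{theorem}

We use the notation of Section \ref{sec:counting} with $Y=M$, and we write $\chi=\chi(M)$. Thus $m=e(\chi-1)$. Let $\Phi_{ij}$ and $\Psi_i$ be the products of the elements of $A_{ij}$ and $Z_i$, with $\Psi_i=1$ if $F_i$ is a point.

For a prime $\mathfrak p\subseteq\Lambda$, the localization theorem identifies $H_T^*(M)_{\mathfrak p}$ with $H_T^*(M^H)_{\mathfrak p}$, where $H$ is the subtorus annihilated by $\mathfrak p\cap V$. If $\mathfrak p$ has height at most two, then the components of $M^H$ are standard, so this is a free submodule of $H_T^*(M^T)_{\mathfrak p}$. Let $\cH\subseteq H_T^*(M^T)$ be the intersection of these modules over the primes of height one. It is a graded, reflexive $\Lambda$--module and a subring. Moreover, $\cH_{\mathfrak p}=H_T^*(M)_{\mathfrak p}$ whenever $\mathfrak p$ has height at most two.

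\begin{lemma}\label{lem:free}
The module $\cH$ is free, with generators in degrees $0,2e,\ldots,2e(\chi-1)$. If all vertices are points, then there are $q_i\in\Sym^eV$ such that $q_i-q_j\doteq\Phi_{ij}$ for all $i\neq j$.
\end{lemma}

\begin{proof}
Order the vertices and put $\chi_k=\chi(F_k)$. The classes $y_k^i$ with $0\leq i<\chi_k$ form a $\Lambda$--basis of $H_T^*(M^T)$. Give $y_k^i$ the number $s=\chi_0+\cdots+\chi_{k-1}+i$, and put
\[g_s=\Psi_k^i\prod_{j<k}\Phi_{jk}^{\chi_j}.\]
Then $g_sy_k^i$ has degree $2es$. Let $\cH_s$ consist of the elements of $\cH$ whose coefficients numbered below $s$ vanish, and let $J_s\subseteq\Lambda$ be the ideal of their coefficients numbered $s$.

Let $\mathfrak p$ have height at most two, and let $P$ be a component of $M^H$ with equivariant generator $x$. As $F_k$ ranges over the vertices of $P$, the classes
\[(x-q_k^P)^i\prod_{j<k,\ F_j\subseteq P}(x-q_j^P)^{\chi_j},\qquad0\leq i<\chi_k,\]
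form a basis of $H_T^*(P)$, where $q_j^P$ is the value of $x$ at $F_j$. By Lemma \ref{lem:standard}, the first nonzero term of such a class is $g_sy_k^i$, up to a unit of $\Lambda_{\mathfrak p}$. Hence $(J_s)_{\mathfrak p}=g_s\Lambda_{\mathfrak p}$. It follows that $J_s=g_sI_s$, where $I_s$ is $\Lambda$ or an ideal of height at least three. In either case, $\Ext^1(I_s,\Lambda)=0$.

Assume by descending induction that $\cH_{s+1}$ is free. Then $0\to\cH_{s+1}\to\cH_s\to J_s\to0$ splits. Since $\cH_s$ is reflexive, so is $I_s$, and therefore $I_s=\Lambda$. This proves the first claim.

For the second, let $q_i$ be the values of the generator of degree $2e$. It is unique up to scaling and adding constants. An ordering that starts with $F_i$ and $F_j$ shows that $q_i-q_j\doteq\Phi_{ij}$.
\end{proof}

\begin{lemma}\label{lem:signature}
We have $|\sigma(M)|\leq1$.
\end{lemma}

\begin{proof}
Fix a generic element $\xi$ of the Lie algebra of $T$, and orient each vertex $F$ by the complex structure that $\xi$ induces on its normal bundle $\nu_F$. Then $\sigma(M)=\sum\sigma(F)$ (see \cite[Theorem 2.4]{De}). Consider the pairing
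\[\langle a,b\rangle=\sum_F\int_F\frac{ab}{\operatorname{eul}_T(\nu_F)}.\]
Evaluated at $\xi$, it is a nondegenerate form on the $\chi$--dimensional space $H^*(M^T;\mathbb R)$. Each Euler class has positive constant term and can be deformed to $1$ through units, so this form has signature $\sum\sigma(F)$.

For $a,b\in\cH$, the integration formula shows that $\langle a,b\rangle$ lies in $\Lambda_{\mathfrak p}$ for every prime of height one, and hence in $\Lambda$. So it vanishes if $\deg a+\deg b<n=2e(\chi-1)$. The first $\lfloor\chi/2\rfloor$ generators in Lemma \ref{lem:free} therefore span an isotropic subspace of that dimension.
\end{proof}

It remains to restrict $e$. We regard directions as points of a real projective space. By \eqref{local}, a line $U$ has $|A_{ij}\cap U|\leq2$ whenever $\chi(M_{F_i}(U))\geq3$.

\begin{lemma}\label{lem:isolated}
If $\chi\geq3$ and $e\geq3$, then all vertices are points.
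\end{lemma}

\begin{proof}
Suppose that $\dim F_0>0$, and put $Z=Z_0$. If $F_0$ is the only vertex, then $\chi(F_0)\geq3$. So $e(F_0)+|Z\cap U|\leq2$ for every line $U$, which contradicts $e(F_0)+|Z|\geq3$.

Otherwise, let $A=A_{0j}$ for some $j\neq0$. For every point or line $U$ meeting $A$,
\[|A\cap U|=e(F_0)+|Z\cap U|\leq2.\]
Since $|A|\geq3$, the points of $A$ are distinct and no three are collinear. It follows that $e(F_0)=1$, that $|Z|\geq2$, and that $Z$ is disjoint from $A$. A line through two points of $A$ contains exactly one point of $Z$, and a line joining $Z$ to $A$ contains exactly two points of $A$.

A plane through three points of $A$ contains a point of $Z$, which matches the points of $A$ in that plane in pairs. So the plane contains a fourth point of $A$. Projecting from a point of $A$ and applying the Sylvester--Gallai theorem, we see that $A$ spans a projective plane. This plane contains $Z$.

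Suppose that $Z$ lies on a line. This line misses $A$ because $|Z|\geq2$, so we may send it to infinity. Let $a,a',a''$ be consecutive vertices of the convex hull of $A$. The parallel to $aa''$ through $a'$ meets $Z$ but contains only one point of $A$, which is impossible. So $\spn Z=\spn A_{0j}$ has dimension three for every $j$. This gives $d=3$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:net}
If $\chi\geq3$ and $e\geq3$, then $d=4$ and $e\geq4$.
\end{lemma}

\begin{proof}
All vertices are points. The \emph{span} of a triple $i,j,l$ is the span of $A_{ij}\cup A_{il}\cup A_{jl}$. The triple is \emph{degenerate} if these three multisets coincide.

\emph{Step 1: Some triple is nondegenerate.} Otherwise, all $A_{ij}$ equal one multiset $A$, and no line contains more than two of its elements. Choose distinct $\alpha,\alpha'\in A$. The faces $R=M_{F_0}(\alpha)$ and $R'=M_{F_0}(\alpha')$ contain every vertex, and $e(R)=1$. In $M_{F_0}(\alpha+\alpha')$, the only weight directions are $\alpha$ and $\alpha'$. So the weights of $R$ at each vertex are the weights of the normal bundle of $R'$ in this face. Modulo $\alpha'$ these are constant up to sign, as $R'$ is connected. Hence the weights of $R$ are the same at all vertices, up to sign.

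Let $t_0\alpha,t_1\alpha,\ldots$ be the values of an equivariant generator for $R$, with $t_0<t_1<\cdots$. By the integration formula, the product of the weights at the $i$--th vertex is a fixed multiple of $\pm\prod_{j\neq i}(t_i-t_j)$. Since $\chi\geq3$, its absolute value is larger for $i=0$ than for $i=1$, a contradiction.

\emph{Step 2: The span of a nondegenerate triple has dimension at most four, with equality only if $e\geq4$.} The dimension bound is a case of a theorem of Edelstein and Kelly \cite{EK}, and we include a proof. By the counting lemma, a point lying in two of the three multisets lies in all of them with equal multiplicity. Remove these common points. This leaves disjoint, non-empty multisets $A,B,C$ such that a subspace meeting two of them contains equally many elements of all three. The line joining a common point to a point of $A$ contains a point of $B$, so the span is unchanged.

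Fix a line $\ell$ meeting $A$ and $B$, and project the points of $A\cup B\cup C$ off $\ell$ from $\ell$. Two image points correspond to planes $U_1,U_2\supseteq\ell$. Choose $\alpha\in A$ in $U_1\setminus\ell$ and $\beta\in B$ in $U_2\setminus\ell$. The line $\alpha\beta$ contains a point of $C$, which lies in neither plane. So the line through any two image points contains a third. By the Sylvester--Gallai theorem, the image is collinear, and the span has dimension at most four. If equality holds, then the image has at least three points. Each accounts for an element of $A$ off $\ell$, so $e\geq4$.

\emph{Step 3: If a triple $0,1,2$ has span $W\neq V$, then $\spn A_{01}=W$.} Choose a vertex $k$ with $A_{0k}\not\subseteq W$, and let $v\notin W$ span an element of $A_{0k}$. By the counting lemma, $A_{0k}$, $A_{1k}$, and $A_{2k}$ miss $W$ and lie in $W+\Q v$. So Lemma \ref{lem:free} gives
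\[q_k-q_i=c_i\prod_{s=1}^e(v+w_{is}),\qquad c_i\neq0,\quad w_{is}\in W,\quad i=0,1,2.\]
These three polynomials in $v$ differ by elements of $\Sym^eW$. Since $e\geq3$, the sums $\sum_sw_{is}$ and $\sum_sw_{is}^2$ do not depend on $i$. After translating $v$ by an element of $W$, the first sum is zero. The second sum determines the span $U$ of $w_{i1},\ldots,w_{ie}$, so $U$ does not depend on $i$.

By the counting lemma, the points of $A_{ij}$ for $i,j\leq2$ are exactly the directions of the differences $w_{is}-w_{jt}$. These differences span $U$. Hence $A_{01}$, $A_{02}$, and $A_{12}$ all span $U$, and $U=W$.

\emph{Step 4.} Take a nondegenerate triple $0,1,2$. If its span $W$ is not $V$, choose $k$ as in Step 3. The triple $0,1,k$ is then nondegenerate, and its span is strictly larger than $\spn A_{01}$. By Step 3, its span is $V$. In either case some nondegenerate triple spans $V$, and Step 2 completes the proof.
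\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:recognition}]
If $\chi=2$ or $e\leq2$, then $m=e(\chi-1)$ gives one of the first three values. Otherwise $d=4$, $e\geq4$, and all vertices are points. Since $m\leq11$, we have $\chi=3$ and $n\in\{16,20\}$. A generic circle in $T$ then has exactly three fixed points. By Wiemeler \cite[Theorem 1.3]{Wie}, this forces $n$ to have the form $4\cdot2^a$ or $8(2^a+2^b)$, so $n=16$. The signature is determined by Lemma \ref{lem:signature} and the congruence $\sigma(M)\equiv\chi(M)\bmod2$.
\end{proof}

\section{Connectivity of the one-skeleton}\label{sec:connected}

\begin{theorem}\label{thm:connected}
If \eqref{range} holds, then the one-skeleton of every face is connected.
\end{theorem}

Call a face \emph{split} if its one-skeleton is disconnected. Fix $d$, and suppose that $M$ has the smallest dimension among the manifolds that satisfy \eqref{range} and have a split face. For every split face, the thinning lemma then holds with $M'=M$. In particular, \emph{split faces are toral}.

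Let $Q$ be a split face of smallest dimension, and let $c$ be its corank. Put
\[a=m(Q),\qquad N=2^{r(Q)}.\]
Choose vertices $F,F'$ in different components of the one-skeleton of $Q$. A split face has odd cohomology. So by Theorems \ref{thm:NW} and \ref{thm:ranktwo}, $c\leq2$, and if $c=2$, then $d\geq5$ and $Q$ has three normal directions.

Let $Y\supseteq Q$ be a toral face, and let $g,g'\in T_Y$ be involutions that induce the same non-trivial element of $T_Q$. Let $P$ be the component of $Y^g$ through $F$, and let $P'$ be the component of $Y^{g'}$ through $F'$. We call $(P,P')$ a \emph{pair in $Y$}.

\begin{lemma}[Averaging lemma]
Let $G,G'\subseteq T_Y$ be subgroups that map isomorphically onto the $2$--torsion subgroup of $T_Q$. Let $w$ be the number of weights of $Y$ at $F$ that are trivial on $G$, counted with multiplicity, and define $w'$ likewise using $F'$ and $G'$. If the $N-1$ pairs determined by $G$ and $G'$ are all disjoint, then
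\[m(Y)\geq N-1+\tfrac N2(w+w').\]
In particular, if every pair in $Y$ is disjoint, then $m(Y)\geq(r(Y)-r(Q)+1)N-1$.
\end{lemma}

\begin{proof}
A character of $G$ is trivial on all or on half of $G$. So the sum of $m(P)$ over $g\in G\setminus\{1\}$ is at least $\frac N2(m(Y)+w)-m(Y)$, and similarly for $G'$. By Frankel's theorem, each disjoint pair has $m(P)+m(P')\leq m(Y)-1$. Summing gives the first claim.

For the second, choose $r(Y)-r(Q)$ normal weights of $Q$ in $Y$ at $F$ that are independent modulo $V_Q$. They generate $L_Y/L_Q$, so their common kernel maps isomorphically onto $T_Q$. Let $G$ be its $2$--torsion subgroup, and define $G'$ in the same way at $F'$. Then $w,w'\geq r(Y)-r(Q)$.
\end{proof}

No proper face of $Q$ is split, so every pair in $Q$ is disjoint. Hence
\begin{equation}\label{abound}
a\geq N-1.
\end{equation}
Since $m<2^d-1$, it follows that $c\geq1$.

\begin{lemma}[Intersection lemma]
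Suppose that $\mu=m(Y)-a<a$ and that the faces of a pair $(P,P')$ in $Y$ intersect. Then $g\neq g'$, both $P$ and $P'$ are split, and $a\leq2\mu-1$. If $a=2\mu-1$, then some face of rank less than $r(Q)$ has odd cohomology.
\end{lemma}

\begin{proof}
Write $\sim$ for the relation of lying in the same component of the one-skeleton of $Y$. Part (3) of the counting lemma, with $P_1=P_2=Q$, shows that $F\not\sim F'$.

Let $E\subseteq P\cap P'$ be a vertex, and suppose that $E\sim F'$. Then $P$ is split, so it is toral and $m(P)\geq a$. By part (3) again, $P$ contains a vertex that is joined to $F'$ in the one-skeleton of $Q$. By the connectedness lemma, $P\cap Q$ is connected. It is therefore a split face properly contained in $Q$, a contradiction. So $E\not\sim F'$, and symmetrically $E\not\sim F$. Thus $P$ and $P'$ are both split. Also $g\neq g'$, since otherwise $P=P'$ and we could take $E=F'$.

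Now $m(P),m(P')\geq a$, so $K=P\cap Q$ and $K'=P'\cap Q$ are connected. They form a pair in $Q$ and hence are disjoint. As $m(K),m(K')\geq a-\mu$, Frankel's theorem in $Q$ gives $2(a-\mu)\leq a-1$, that is, $a\leq2\mu-1$.

Suppose that equality holds. Then $a$ is odd, $m(P)=m(P')=a$, and the inclusions of $K$ and $K'$ into $Q$ are $(a-1)$--connected. Since $P$ and $P'$ are toral and do not contain $Q$, the faces $K$ and $K'$ have rank less than $r(Q)$. If neither has odd cohomology, then Poincar\'e duality gives
\[\sum_ib_{2i}(Q)\leq2\min\{\chi(K),\chi(K')\}\leq\chi(K)+\chi(K')\leq\chi(Q).\]
So $Q$ has no odd cohomology, which is impossible for a split face.
\end{proof}

\begin{lemma}\label{lem:corankone}
If $r(Y)=r(Q)+1$, then $m(Y)\geq\min\{2a,2N-1\}$.
\end{lemma}

\begin{proof}
Suppose that $m(Y)<2a$ and $m(Y)\leq2N-2$, and put $\mu=m(Y)-a$. By the averaging lemma, some pair in $Y$ intersects. So $a\leq2\mu-1$.

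Pairs with $g=g'$ are disjoint by the intersection lemma. Let $\delta$ be a normal weight of $Q$ in $Y$ at $F$ or at $F'$, and let $G=G'$ be its kernel on the $2$--torsion of $T_Y$. The averaging lemma gives $w+w'\leq1$. Hence the $2\mu$ normal weights at $F$ and $F'$ are pairwise distinct modulo two. All are non-trivial on the involution that fixes $Q$, and there are only $N$ such classes. So $2\mu\leq N$.

With \eqref{abound}, this gives $a=2\mu-1=N-1$ and $m(Y)=\frac32N-1$. If $d\geq5$ and $c=1$, then $m=3\cdot2^{d-2}-1$, contrary to \eqref{range}. Otherwise $d=4$ or $c=2$. Then faces of rank less than $r(Q)$ have no odd cohomology, by Theorem \ref{thm:ranktwo} or \ref{thm:NW}, and this contradicts the intersection lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:connected}]
If $c=1$, then Lemma \ref{lem:corankone} and \eqref{abound} give $m\geq2N-2=2^d-2$, contrary to \eqref{range}. So $c=2$, $N=2^{d-2}\geq8$, and $m\leq3N-2$.

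Let $Y_1,Y_2,Y_3$ be the faces determined by the normal directions of $Q$, and let $\mu_i$ be the multiplicities. Thus $m=a+\mu_1+\mu_2+\mu_3$. If $a=N-1$, then Lemma \ref{lem:corankone} gives $\mu_i\geq a$, so $m\geq4N-4$, which is too large. Hence $a\geq N$, and
\begin{equation}\label{mubound}
a+\mu_i\geq2N-1\qquad\text{for }i=1,2,3.
\end{equation}
Summing, we get $m+2a\geq6N-3>2m$. So $m<2a$.

We claim that every vertex $E$ lies in some $Y_i$. This is a form of the containment lemma of \cite{AK}. The $Y_i$ are the fixed-point components through $Q$ of the three involutions $s_i$ in the two-torus fixing $Q$. Let $X_i$ be the fixed-point component of $s_i$ through $E$. Every weight at $E$ is trivial on some $s_i$, so $\sum m(X_i)\geq m$. Hence $\sum(m(X_i)+m(Y_i))\geq2m+2a>3m$, and Frankel's theorem gives $X_i=Y_i$ for some $i$.

Since $m<3N-1$, the averaging lemma yields a pair $(P,P')$ in $M$ with a common vertex, which we may assume lies in $Y_1$. By the intersection lemma, $P$ and $P'$ are split, so $m(P),m(P')\geq a$. Therefore $P\cap Y_1$ and $P'\cap Y_1$ are connected, and they form an intersecting pair in $Y_1$. The intersection lemma in $Y_1$ gives $2\mu_1\geq a+1$.

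Combining this with \eqref{mubound} for $i=2,3$, and then with $\mu_2,\mu_3\geq1$, we obtain
\[2m\geq8N-3-a\qquad\text{and}\qquad2m\geq3a+5.\]
Three times the first inequality plus the second gives $8m\geq24N-4$. This contradicts $m\leq3N-2$.
\end{proof}

\section{Euler characteristic, signature, and rational ellipticity}\label{sec:main}

\begin{theorem}\label{thm:main}
If \eqref{range} holds, then $\chi(M)$ and $|\sigma(M)|$ agree with those of a compact rank one symmetric space of dimension $n$.
\end{theorem}

\begin{proof}
The one-skeleton of $M$ is connected by Theorem \ref{thm:connected}, so Theorem \ref{thm:recognition} applies.
\end{proof}

\begin{theorem}\label{thm:elliptic}
Assume \eqref{range}. If $M$ has no odd cohomology, in particular if $M$ is rationally elliptic, then $M$ is rationally homotopy equivalent to $\s^n$, $\CP^{n/2}$, $\HP^{n/4}$, or the Cayley plane.
\end{theorem}

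\begin{proof}
A rationally elliptic space with positive Euler characteristic has no odd cohomology. We apply \cite[Theorem C(b)]{KWW}, which concerns an effective action of $T^d$, $d\geq4$, on a closed, oriented manifold without odd cohomology. It states that such a manifold has the cohomology ring of a rank one symmetric space, provided that it has the positive Euler characteristic of such a space of the same dimension, and that all fixed-point components of subtori of codimension two are standard. These hypotheses hold by Theorems \ref{thm:main} and \ref{thm:ranktwo}. A truncated polynomial algebra on one generator is intrinsically formal, so the cohomology ring determines the rational homotopy type.
\end{proof}

\end{document}
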